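\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{R}^{N\times n}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Leb}{\mathscr{L}^n}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\BV}{BV}
\DeclareMathOperator{\di}{div}

\begin{document}
\title{Partial regularity for relaxed minimizers of area growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every $L^1$ limit of a minimizing sequence for the non-parametric area integral is a real analytic solution of the minimal surface system outside a closed null set. The dimension, the codimension and the Lipschitz boundary values are arbitrary. The result is a case of an $\varepsilon$-regularity theorem for strongly quasiconvex integrands that grow like the $p$-th power of the area element. Every $p\ge1$ is admitted when $n\le3$, while for $n\ge4$ we require $p<\frac{n}{n-1}$ or $p>n-1$. Polyconvexity is not assumed.
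\end{abstract}
\maketitle

\section{Introduction}

Our subject is the interior regularity of generalized solutions to the non-parametric Plateau problem in arbitrary codimension. Let $\Omega\subset\R^n$, $n\ge2$, be bounded and open. The graph of a Lipschitz map $v\colon\Omega\to\R^N$ has area $\int_\Omega J(\nabla v)\dd x$, where
\[
J(z)=\sqrt{\det(I+z^tz)}=|M(z)|,\qquad M(z)=(1,z,\wedge_2z,\dots,\wedge_nz),
\]
and $\wedge_kz$ is the array of $k\times k$ minors of $z\in\M$. Fix a compactly supported Lipschitz map $g\colon\R^n\to\R^N$, and let $\Lip_g$ be the class of Lipschitz maps on $\R^n$ that agree with $g$ off $\Omega$. We wish to minimize
\begin{equation}\label{problem}
\int_\Omega F(\nabla v)\dd x\qquad\text{over }v\in\Lip_g,
\end{equation}
first of all for $F=J$.

For $N=1$ the integrand $J$ is convex and of linear growth, and the theory is classical. For $n,N\ge2$ it is not convex. It grows linearly on matrices of rank one, but like $|z|^{\min\{n,N\}}$ along rays of full rank. Classical solutions exist for small data on convex domains \cite{Wang}. However, \textsc{Lawson \& Osserman} \cite{LO} found smooth data on the unit ball of $\R^4$ for which the minimal surface system has no Lipschitz solution. One therefore follows \textsc{Lebesgue} and passes to the relaxed functional
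\begin{equation}\label{relax}
\mathscr F_g[u]=\inf\Big\{\liminf_{j\to\infty}\int_\Omega F(\nabla u_j)\dd x:\ u_j\in\Lip_g,\ u_j\to u\text{ in }L^1(\Omega)\Big\}.
\end{equation}
Its minimizers are exactly the $L^1$ limits of minimizing sequences for \eqref{problem}.

For $F=J$, $n\ge3$ and $N\ge2$ it has not been known, as far as we are aware, whether these minimizers must be smooth anywhere. The parametric theory of \textsc{Almgren} \cite{Almgren} and \textsc{Allard} \cite{Allard} uses deformations that do not preserve the class of graphs. The non-parametric theory works with integral functionals, whereas \textsc{Acerbi \& Dal Maso} \cite{AD} showed that the relaxed area is not even subadditive as a function of the domain.

We treat a class of integrands that contains $J$. Fix $p\ge1$ and take as \emph{reference integrand}
\[
E(z)=J(z)^p-1 .
\]
In the absence of an integral representation we work with the sequences themselves. We call a sequence of locally Lipschitz maps $u_j\colon\Omega\to\R^N$ \emph{locally minimizing} if for every open $O\Subset\Omega$ we have $\sup_j\int_OJ(\nabla u_j)^p\dd x<\infty$ and
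\begin{equation}\label{locmin}
\delta_j(O):=\sup_\varphi\int_O\big(F(\nabla u_j)-F(\nabla u_j+\nabla\varphi)\big)\dd x\to0 .
\end{equation}
Here $\varphi$ runs through the Lipschitz maps with compact support in $O$. The \emph{excess} of the sequence on a cube $Q_r(x_0)=x_0+[-r,r]^n\subset\Omega$, relative to $A\in\M$, is
\[
\Phi(x_0,r,A)=\limsup_{j\to\infty}\ r^{-n}\int_{Q_r(x_0)}E(\nabla u_j-A)\dd x .
\]

\begin{theorem}\label{main}
Let $n\ge2$, $N\ge1$ and $p\ge1$, and assume that
\begin{equation}\label{range}
n\le3\qquad\text{or}\qquad p<\tfrac{n}{n-1}\qquad\text{or}\qquad p>n-1 .
\end{equation}
Suppose that for some $\ell,L>0$ the integrand $F\colon\M\to\R$ satisfies
\[
\begin{array}{ll}
(\mathrm H0)\qquad & F\text{ is }C^\infty,\\[3pt]
(\mathrm H1) & |F(z)|\le LJ(z)^p\quad\text{for all }z\in\M,\\[3pt]
(\mathrm H2) & F-\ell J^p\text{ is quasiconvex.}
\end{array}
\]
For each $m\ge1$ there are $\varepsilon_m,c_m>0$, depending only on $m,n,N,p,F$, such that the following holds. Let $(u_j)$ be locally minimizing, and let $u_j\to u$ in $L^1_\loc(\Omega)$. If $Q_r(x_0)\subset\Omega$ and
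\begin{equation}\label{small}
|A|\le m,\qquad\Phi(x_0,r,A)<\varepsilon_m,
\end{equation}
then $u$ is $C^\infty$ in the interior of $Q_{r/2}(x_0)$, and there
\begin{equation}\label{holder}
|\nabla u(x)-\nabla u(x')|^2\le c_m\frac{|x-x'|}{r}\,\Phi(x_0,r,A).
\end{equation}
Furthermore, there is an open set $\Omega_u\subset\Omega$ with $\Leb(\Omega\setminus\Omega_u)=0$ on which $u$ is $C^\infty$ and solves $\di F'(\nabla u)=0$. Along a subsequence, $E(\nabla u_j-\nabla u)\to0$ in $L^1_\loc(\Omega_u)$.
\end{theorem}

The case $p=1$ is admitted in all dimensions, and $F=J$ satisfies the hypotheses with $\ell=L=1$.

\begin{corollary}\label{dirichlet}
Under the hypotheses of Theorem \ref{main} the functional \eqref{relax} has a minimizer in $\BV$, and every minimizer is smooth on an open set of full measure. In particular, for all $n\ge2$, $N\ge1$ and $g$, every minimizer of the relaxed area is a real analytic solution of the minimal surface system on an open subset of full measure in $\Omega$.
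\end{corollary}

Full regularity is false even for the area integral. The Lawson--Osserman cone is the graph of a Lipschitz map $\R^4\to\R^3$ that is singular at the origin, and it minimizes area by \cite{HL}. The hypotheses also allow many integrands that are not polyconvex. Examples are $J^p+tG$, where $G$ is smooth, quasiconvex, non-convex and of linear growth, and $t$ is large.

Partial regularity under quasiconvexity began with \textsc{Evans} \cite{Evans} and \textsc{Acerbi \& Fusco} \cite{AF}. Integrands of linear growth were treated by \textsc{Anzellotti \& Giaquinta} \cite{AG} in the convex case and by \textsc{Gmeineder \& Kristensen} \cite{GK1} in the quasiconvex case. Recent advances include dimension estimates for singular sets \cite{DKMS} and linear growth problems with differential constraints \cite{ILR}. Relaxed minimizers under $(p,q)$-growth were studied by \textsc{Schmidt} \cite{Schmidt} and then in \cite{GK2}, where the range $q<\min\{\frac{np}{n-1},p+1\}$ is reached. The integrand $J^p$ has $q=p\min\{n,N\}$, which lies outside this range whenever $n,N\ge2$.

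The results that do allow growth in all the minors concern polyconvex integrands. The closest one for the area integral is due to \textsc{Giaquinta, Modica \& Sou\v cek} \cite{GMS1}, who studied the partial regularity of minimizers among Cartesian currents. Such currents need not be approximable in area by smooth graphs \cite{GMS2}, so that minimum problem differs from \eqref{relax}. For superlinear growth in the minors, \textsc{Fusco \& Hutchinson} \cite{FH} and \textsc{Esposito \& Mingione} \cite{EM} proved partial regularity of Sobolev minimizers when $p>n-1$. \textsc{Carozza \& Passarelli di Napoli} \cite{CP} treated three-dimensional integrals in which $|\nabla u|^2$ is added to subquadratic functions of the higher minors. For relaxed minimizers, Theorem \ref{main} dispenses with polyconvexity and removes the condition $p>n-1$ entirely when $n=3$.

\begin{remark}
We make no assertion about the dimension of $\Omega\setminus\Omega_u$ or about attainment of the boundary values. When $p>1$ we do not claim that relaxed minimizers also minimize the integral among all Sobolev maps of finite energy. The exponents $\frac n{n-1}\le p\le n-1$ remain open for $n\ge4$.
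\end{remark}

The proof rests on the linearization discovered in \cite[Section 4.3]{GK1}. Its point is that an error in the linearized system which is controlled only in $L^1$, and so can be tested only with Lipschitz maps, is still small enough. By duality, the minimizer differs from a solution of the linear system by a \emph{superlinear} power of the excess, provided that the difference is measured by the reference integrand. Neither $W^{1,2}$ bounds nor higher integrability are needed. This suits our problem, since $|F'|$ is bounded by nothing better than the energy density, and the energy may concentrate along the sequence. We use the argument in transposed form, with a potential in place of the test map of \cite{GK1}.

What does not carry over from \cite{GK1} is the Caccioppoli inequality. Multiplying a map $v$ by a cut-off function $\rho$ produces minors of size $|v||\nabla\rho|J(\nabla v)$. These are out of control unless $v$ is bounded on the boundary of the region, and the condition $p>n-1$ in \cite{FH} provides just such a bound. We construct instead a nonlinear cut-off that controls all minors. It proceeds over the skeleta of a grid, as in the lemma of \textsc{Luckhaus} \cite{Luckhaus}, and fills in one face at a time. For small $p$ the filling combines the projections of \textsc{Federer \& Fleming} \cite{FF} with a fact familiar from \textsc{White}'s work \cite{White}: maps of deficient rank can be coned off at no cost in volume. On two-spheres we pass to a tree formed by level sets of a distance function, a device known from \textsc{Gromov}'s width estimates for surfaces \cite{Gromov}.

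\subsection{Organization of the paper}
Section \ref{sec:prelim} contains notation and elementary estimates. In Section \ref{sec:cut} we construct the cut-off, and only there is \eqref{range} used. Theorem \ref{main} and Corollary \ref{dirichlet} are proved in Section \ref{sec:proof}. Section \ref{sec:ext} deals with local minimizers.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Cubes are closed and parallel to the axes unless stated otherwise. We write $Q_r=Q_r(0)$, and $\mathring Q$ for the interior of $Q$. The tangential derivative on a sphere, or on a face of a cube, is $\nabla_\tau$. Integrals over such sets are taken with respect to the Hausdorff measure of the appropriate dimension. The mean value of $v$ is $\bar v$. We use $J$ and $E$ for linear maps between any Euclidean spaces, whose dimensions will always be bounded in terms of $n$ and $N$. Constants $c$ may depend on $n,N,p$, and other dependences are indicated.

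\subsection{Auxiliary estimates for the reference integrand}
Put $e(t)=(1+t^2)^{p/2}-1$ for $t\ge0$, and $\bar p=\max\{2,p\}$. The function $e$ is convex and increasing. It is comparable to $t^2$ on bounded intervals and to $t^p$ on $[1,\infty)$. Hence for $s,t\ge0$ and $\lambda\ge1$,
\begin{equation}\label{eprop}
e(\lambda t)\le c\lambda^{\bar p}e(t),\qquad e(s+t)+e'(t)s\le c\big(e(s)+e(t)\big).
\end{equation}

\begin{lemma}\label{alg}
For $m\ge1$ the following hold with $c=c(m)$.

\emph{(a)} We have $e(|z|)\le E(z)$, with equality if $z$ has rank at most one. Moreover $E(z)\le c|z|^2$ if $|z|\le m$, and $J(z)^p\le cE(z)$ if $|z|\ge1$. In particular $|z|\le c\big(E(z)^{1/2}+E(z)\big)$.

\emph{(b)} If $|\xi|\le m$, then $J(z+\xi)\le cJ(z)$ and $E(z+\xi)\le c\big(E(z)+|\xi|^2\big)$.

\emph{(c)} If $P_1,P_2$ are linear maps of norm at most $m$, then $J(P_1zP_2)\le cJ(z)$ and $E(P_1zP_2)\le cE(z)$.
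\end{lemma}

\begin{proof}
Part (a) follows from $J(z)^2=1+|z|^2+\sum_{k\ge2}|\wedge_kz|^2$. The entries of $M(z+\xi)$ and of $M(P_1zP_2)$ are linear combinations of the entries of $M(z)$, with coefficients bounded in terms of $m$. This gives the bounds for $J$. The bounds for $E$ follow from (a) by considering $|z|\le1$ and $|z|>1$ separately.
\end{proof}

\begin{lemma}\label{poincare}
\emph{(a)} Let $v$ be Lipschitz on $\Sp^k$, and let $\Lambda_v(x,x')$ be the length of the curve obtained by restricting $v$ to a great circle through $x$ and $x'$. Then
\[
\int_{\Sp^k}e(|v-\bar v|)\le c\int_{\Sp^k}\int_{\Sp^k}e\big(\Lambda_v(x,x')\big)\le c\int_{\Sp^k}e(|\nabla_\tau v|).
\]
\emph{(b)} If $v$ is Lipschitz on $Q_1$, then $\big\|e(|v-\bar v|)\big\|_{L^{n/(n-1)}(Q_1)}\le c\int_{Q_1}e(|\nabla v|)\dd x$.
\end{lemma}

\begin{proof}
(a) The first bound is Jensen's inequality. For the second, apply Jensen's inequality and \eqref{eprop} on each great circle. Then note that averaging over the great circles yields a rotation invariant measure on $\Sp^k$.

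(b) Jensen's inequality on segments gives $\int e(|v-\bar v|)\le c\int e(|\nabla v|)$. Now apply the embedding $W^{1,1}\subset L^{n/(n-1)}$ to $e(|v-\bar v|)$ and use \eqref{eprop}.
\end{proof}

\subsection{Legendre--Hadamard elliptic systems}
Let $\bA$ be a symmetric bilinear form on $\M$ with $|\bA|\le\beta$ and $\bA[\xi,\xi]\ge\alpha|\xi|^2$ for all $\xi$ of rank one, where $\alpha>0$. The operator $\di\bA\nabla$ has a fundamental solution $\Gamma$ that is smooth off the origin. For $k\ge1$ it satisfies $|\nabla^k\Gamma(x)|\le c(k,\alpha,\beta)|x|^{2-n-k}$; see \cite[Chapter 6]{Morrey}. We record two standard consequences.

\begin{lemma}\label{linear}
\emph{(a)} If $h\in L^1(Q_1)$ solves $\di\bA\nabla h=0$ in $\mathring Q_1$ in the sense of distributions, then $h$ is smooth there and
\[
\sup_{Q_{1/2}}\big(|h|+|\nabla h|+|\nabla^2h|\big)\le c(\alpha,\beta)\int_{Q_1}|h|\dd x .
\]
\emph{(b)} Let $\lambda$ be a finite $\M$-valued measure on $Q_1$, and let $1\le q<\frac n{n-1}$. Then $\psi=\Gamma*\di\lambda$ solves $\di\bA\nabla\psi=\di\lambda$, and $\|\psi\|_{L^q(Q_1)}\le c(\alpha,\beta,q)|\lambda|(Q_1)$.
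\end{lemma}

\subsection{Quasiconvexity}
A continuous $G\colon\M\to\R$ is quasiconvex if $\int_{\R^n}(G(z+\nabla\varphi)-G(z))\dd x\ge0$ for all $z\in\M$ and all compactly supported Lipschitz $\varphi$. Such a $G$ is convex along lines of rank one. Equality holds when $G$ is a minor, so convex functions of $M(z)$, and in particular $J^p$, are quasiconvex. See \cite{Dacorogna} for these facts.

\section{Cutting off with control of the minors}\label{sec:cut}

\begin{proposition}\label{fill}
Let $1\le k\le n-1$, and assume that $p>k$, or $p<\frac{k+1}k$, or $k=2$. Let $K\ge1$, and let $v\colon\Sp^k\to\R^N$ be Lipschitz with
\[
\eta:=\int_{\Sp^k}E(\nabla_\tau v)\le K .
\]
Then $v$ has a Lipschitz extension $w$ to the closed unit ball $\mathbb B\subset\R^{k+1}$ such that $\int_{\mathbb B}E(\nabla w)\dd x\le c(K)\eta$.
\end{proposition}

\begin{proof}
We may assume $\eta>0$, since otherwise $v$ is constant. By the \emph{cost} of a Lipschitz homotopy $H\colon[0,1]\times\Sp^k\to\R^N$ we mean the integral of $E(\nabla H)$. By Lemma \ref{alg}(c), up to $N+1$ consecutive homotopies can be placed in the shell $\{\frac12\le|x|\le1\}$ with energy at most $c$ times the sum of their costs. If $|\partial_sH|\le m$, then Lemma \ref{alg}(b) gives
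\begin{equation}\label{cost}
E(\nabla H)\le c(m)\big(E(\nabla_\tau H)+|\partial_sH|^2\big),\qquad J(\nabla H)\le c(m)J(\nabla_\tau H).
\end{equation}

\medskip\noindent\emph{Case 1: $p>k$.}
Assume $\bar v=0$. Morrey's inequality gives $|v|\le c(K)$, so that $|v|^2\le c(K)e(|v|)$. By \eqref{cost} and Lemma \ref{poincare}(a), the homotopy $(1-s)v$ has cost at most $c(K)\eta$. We put $w=0$ for $|x|\le\frac12$.

\medskip\noindent\emph{Case 2: $p<\frac{k+1}k$.}
Assume $\bar v=0$, and put
\[
G=\{|v|>1\},\qquad I(f)=\int_GJ(\nabla_\tau f)^p .
\]
Lemma \ref{poincare}(a) gives $\Hm^k(G)\le c\eta$. Fix $\chi\in C_c^\infty(\R^N)$ equal to $1$ on the unit ball. Since $|\chi(y)y|^2\le c\,e(|y|)$, the homotopy $v-s\chi(v)v$ has cost at most $c\eta$. It ends at a map $f_N$ that vanishes off $G$ and satisfies $I(f_N)\le c\eta$. The constants so far do not depend on $K$.

Let $X_j$ be the $j$-skeleton of the cubical grid with vertex set $\delta\mathbb Z^N$. For $j=N,N-1,\dots,k$ we pass from a Lipschitz map $f_j\colon\Sp^k\to X_j$ to a Lipschitz map $f_{j-1}\colon\Sp^k\to X_{j-1}$. Both maps will vanish off $G$, and we shall have
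\begin{equation}\label{ffstep}
|f_j-f_{j-1}|\le\sqrt N\delta,\qquad I\big((1-s)f_j+sf_{j-1}\big)\le c_0I(f_j)\quad(0\le s\le1),
\end{equation}
with $c_0$ independent of $\delta$ and $K$. It follows that $I(f_j)\le c_1\eta\le c_1K$ at every stage, with $c_1$ also independent of $\delta$ and $K$. We fix $\delta$ by $(\delta/2)^k=4c_1K$.

To carry out the step, put $\gamma=p\min\{k,j-1\}$. Our assumption on $p$ gives $\gamma<j$. Let $\sigma$ be one of the finitely many relatively open $j$-cells that meet $f_j(\Sp^k)$, and let $\sigma'$ be the concentric $j$-cube of half the side length. Note that $f_j^{-1}(\sigma)\subset G$, because the origin is a vertex. Since $\gamma<j$, the mean of $(\delta/|y-a|)^\gamma$ over $a\in\sigma'$ is at most $c$ for every $y\in\sigma$. So at least half of the points $a\in\sigma'$ satisfy
\begin{equation}\label{centre}
\int_{f_j^{-1}(\sigma)}\Big(\frac{\delta}{|f_j-a|}\Big)^{\gamma}J(\nabla_\tau f_j)^p\le c\int_{f_j^{-1}(\sigma)}J(\nabla_\tau f_j)^p .
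\end{equation}
The compact set $f_j(\Sp^k)$ is $\Hm^j$-null if $j>k$. If $j=k$, the area formula bounds its measure by $I(f_k)\le\frac14\Hm^k(\sigma')$. We can therefore choose $a\in\sigma'\setminus f_j(\Sp^k)$ satisfying \eqref{centre}.

Let $P$ be the radial projection from $a$ onto $\partial\sigma$ in each such cell, and the identity on $X_{j-1}$. The map $f_{j-1}=P\circ f_j$ is Lipschitz, as $f_j$ stays at a positive distance from the centres. In $\sigma$ the map $P$ is piecewise smooth. Its derivative along $\sigma$ has rank at most $j-1$ and norm at most $c\delta/|y-a|$. Hence the minors of order at most $k$ of $(1-s)\mathrm{Id}+s\nabla P(y)$ are bounded by $c(\delta/|y-a|)^{\min\{k,j-1\}}$. By the Cauchy--Binet formula,
\[
J\big(\nabla_\tau((1-s)f_j+sf_{j-1})\big)^p\le c\Big(\frac\delta{|f_j-a|}\Big)^\gamma J(\nabla_\tau f_j)^p\qquad\text{a.e. on }f_j^{-1}(\sigma).
\]
On $f_j^{-1}(X_{j-1})$ the maps $f_j$ and $f_{j-1}$ agree, and so do their derivatives almost everywhere. Thus \eqref{ffstep} follows from \eqref{centre}. The linear homotopy from $f_j$ to $f_{j-1}$ vanishes off $G$, so by \eqref{cost} its cost is at most $c(K)\eta$.

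Let $f$ be the last map obtained, that is, $f=f_{k-1}$ if $k\le N$ and $f=f_N$ if $k>N$. In both cases $\nabla_\tau f$ has rank at most $k-1$ almost everywhere. We place the homotopies in the outer shell, and for a small $\rho>0$ we put
\[
w(x)=\min\Big\{1,\frac{|x|}\rho\Big\}\,f\Big(\frac x{|x|}\Big)\qquad\text{for }|x|\le\tfrac12 .
\]
For $|x|>\rho$ we have $J(\nabla w)\le|x|^{1-k}J(\nabla_\tau f)(x/|x|)$, and $\nabla w=0$ a.e. off the cone over $G$. Since $p(k-1)<k$, this region contributes at most $cI(f)\le c\eta$. For $|x|<\rho$ the derivative $\nabla w$ has rank at most $k$ and norm at most $C_f/\rho$, with $C_f$ independent of $\rho$. This region contributes $O(\rho^{k+1-pk})$, which is less than $\eta$ when $\rho$ is small.

\medskip\noindent\emph{Case 3: $k=2$.}
Interpolate linearly between $v$ and its mollification at scale $\epsilon$ in a shell of width $\epsilon$. The gradient stays bounded, so the energy in this shell is $O(\epsilon)$. We may therefore assume that $v$ is smooth with $\int E(\nabla_\tau v)\le2\eta$. For small $\kappa>0$ the embedding $\tilde v(x)=(v(x),\kappa x)\in\R^{N+3}$ satisfies $\int E(\nabla_\tau\tilde v)\le3\eta$. It induces a smooth metric $\mathsf g$ on $\Sp^2$, of area at most $\delta^2:=3K+4\pi$, for which $v$ is $1$-Lipschitz. By Lemma \ref{poincare}(a) for $\tilde v$, there is a point $o\in\Sp^2$ whose $\mathsf g$-distance function $d$ satisfies
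\begin{equation}\label{dist}
\int_{\Sp^2}e(d)\le c\eta .
\end{equation}
We may assume $v(o)=0$.

Put $s_0=0$. By the coarea formula we can pick, for each $i\ge1$, a level $s_i\in((2i-1)\delta,2i\delta)$ such that $\Hm^1_{\mathsf g}(\{d=s_i\})\le\delta$. Then $\delta\le s_{i+1}-s_i\le3\delta$ for all $i\ge0$.

Let $U$ be a component of $\{d>s_i\}$, $i\ge1$. Its complement is connected, being the union of the connected set $\{d\le s_i\}$ with the closures of the other components, each of which meets that set. The sphere is unicoherent: if two closed connected sets cover it, their intersection is connected. Applied to $\overline U$ and $\Sp^2\setminus U$, this shows that $\partial U\subset\{d=s_i\}$ is connected. Its $\mathsf g$-diameter is therefore at most $\delta$.

Choose a point of $v(\partial U)$ and call it $y_i(x)$ for all $x\in U$. Put $y_0=0$. A shortest geodesic from $x\in U$ to $o$ reaches $\partial U$ after length $d(x)-s_i$. Hence
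\begin{equation}\label{near}
|v(x)-y_i(x)|\le d(x)-s_i+\delta\qquad\text{when }d(x)>s_i,
\end{equation}
and this also holds for $i=0$. Apply \eqref{near}, with index $i-1$, at the points of $\partial U$. It shows that the function $y_i-y_{i-1}$, which is constant on $U$, has norm at most $4\delta$.

Let $\chi_i(s)$ be $0$ for $s\le s_i$, $1$ for $s\ge s_{i+1}$, and affine in between. Define
\[
H(s,x)=\sum_{i\ge1}\chi_i\big(s\,d(x)\big)\big(y_i(x)-y_{i-1}(x)\big),\qquad f=H(1,\cdot),
\]
where the $i$-th term is zero if $d(x)\le s_i$. The sum is finite. In each term the first factor is Lipschitz and vanishes off $\{d>s_i\}$, while the second is bounded and locally constant on that set. So $H$ and $f$ are Lipschitz, and almost everywhere
\[
\nabla H=\zeta\otimes\nabla(s\,d),\qquad\nabla_\tau f=\zeta'\otimes\nabla_\tau d,\qquad|\zeta|,|\zeta'|\le4 .
\]
In particular $\nabla H$ has rank at most one. Lemma \ref{alg}(a) and the bound $|\nabla_\tau d|\le|\nabla_\tau\tilde v|$ give $E(\nabla H)\le c\big(e(|\nabla_\tau\tilde v|)+e(d)\big)$. By \eqref{dist}, the homotopy $H$ joins $0$ to $f$ at cost at most $c\eta$.

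It remains to join $v$ to $f$. Where $d\le s_1$ we have $f=0$ and $|v|\le d$. Where $s_i<d\le s_{i+1}$ with $i\ge1$, the value of $f$ lies on the segment $[y_{i-1},y_i]$. So \eqref{near} yields
\[
|v-f|\le8\min\{d,\delta\},\qquad\text{whence}\qquad|v-f|^2\le c(K)e(d).
\]
For every tangent vector $\xi$ we have $|\nabla_\tau((1-s)v+sf)\xi|\le4|\nabla_\tau\tilde v\,\xi|$. Thus $\nabla_\tau((1-s)v+sf)=P_1\nabla_\tau\tilde v$ for a linear map $P_1$ of operator norm at most $4$. By Lemma \ref{alg}(c), \eqref{cost} and \eqref{dist}, the linear homotopy from $v$ to $f$ has cost at most $c(K)\eta$. We place the two homotopies in the outer shell and put $w=0$ for $|x|\le\frac12$.
\end{proof}

Under \eqref{range}, the proposition applies to every $k$ with $1\le k\le n-1$. By Lemma \ref{alg}(c) and a bi-Lipschitz change of variables, it also holds with a unit cube of dimension $k+1$ in place of $\mathbb B$.

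A \emph{lattice cube} is a cube $Q=\alpha+[0,1]^n$ with $\alpha\in\mathbb Z^n$, and $\hat Q$ denotes the concentric cube of side $3$. For an integer $i\ge2$ put
\[
S_i=Q_{i+1}\setminus\mathring Q_i,\qquad\hat S_i=Q_{i+2}\setminus\mathring Q_{i-1}.
\]

\begin{proposition}\label{cutoff}
Assume \eqref{range}. Let $v\colon Q_{i+2}\to\R^N$ be Lipschitz, and put $\omega=E(\nabla v)+e(|v|)$. Suppose that $\int_{\hat Q}\omega\dd x\le K$ for every lattice cube $Q\subset S_i$. Then there are a diffeomorphism $\phi$ of $\R^n$ with $|\phi(x)-x|\le\frac14$ and Lipschitz maps $w^\pm\colon Q_{i+2}\to\R^N$ such that
\[
(w^-,w^+)=(v,0)\ \text{ on }\phi(Q_i),\qquad(w^-,w^+)=(0,v)\ \text{ off }\phi(Q_{i+1}),
\]
and
\[
\int_{\phi(S_i)}\big(E(\nabla w^-)+E(\nabla w^+)\big)\dd x\le c(K)\int_{\hat S_i}\omega\dd x .
\]
The constant does not depend on $i$.
\end{proposition}

\begin{proof}
\emph{Step 1. Choice of the grid.} Put $\omega=+\infty$ at the points where $v$ is not differentiable. Fix $\chi\in C^\infty_c((-1,1)^n)$ equal to $1$ on $Q_{1/2}$, and consider
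\[
\phi(x)=x+\sum_{\alpha\in\mathbb Z^n\cap S_i}\chi(x-\alpha)\,\xi_\alpha,\qquad\xi_\alpha\in\R^n,\ |\xi_\alpha|\le\kappa .
\]
We take $\kappa=\kappa(n)>0$ so small that $|\phi(x)-x|\le\frac14$ and $|\nabla\phi-\mathrm{Id}|\le\frac12$. For a lattice cube $Q\subset S_i$ let
\[
X_Q=\sum_\sigma\int_\sigma\omega\circ\phi ,
\]
where the sum runs over the faces $\sigma$ of $Q$ of all dimensions, including the vertices.

Regard the $\xi_\alpha$ as independent and uniformly distributed in the ball of radius $\kappa$. Then $X_Q$ depends only on the $2^n$ variables attached to the vertices of $Q$. For each $x\in Q$ one of these has coefficient $\chi(x-\alpha)=1$. So the law of $\phi(x)$ is carried by $\hat Q$ and has density at most $c$. Consequently the expectation of $X_Q$ is at most $c\int_{\hat Q}\omega\dd x$.

Now fix the $\xi_\alpha$ one after another. Each of them affects at most $2^n$ of the $X_Q$. By Markov's inequality it can be chosen so that none of their conditional expectations grows by a factor larger than $2^{n+1}$. Each $X_Q$ is affected $2^n$ times. We arrive at a map $\phi$ for which
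\begin{equation}\label{goodgrid}
X_Q\le c\int_{\hat Q}\omega\dd x\le cK\qquad\text{for every lattice cube }Q\subset S_i .
\end{equation}

\emph{Step 2. Filling the faces.} Define $\tilde w$ to be $v\circ\phi$ on one of the sets $\partial Q_i$, $\partial Q_{i+1}$ and $0$ on the other. This prescribes $\tilde w$ at all lattice points of $S_i$. We extend it to the remaining faces in order of increasing dimension, in such a way that
\begin{equation}\label{faces}
\int_\sigma E(\nabla_\tau\tilde w)\le c(K)X_Q\qquad\text{whenever $\sigma$ is a face of $Q\subset S_i$ and }\dim\sigma\ge1 .
\end{equation}
For faces contained in $\partial Q_i\cup\partial Q_{i+1}$, this follows from the chain rule and Lemma \ref{alg}(c). On the other edges we interpolate linearly, and \eqref{faces} follows from \eqref{eprop} and the vertex terms of $X_Q$.

Suppose that the faces of dimension $k\ge1$ have been treated, and let $\sigma$ be a remaining face of dimension $k+1$. By \eqref{faces} and \eqref{goodgrid}, the energy of $\tilde w$ on $\partial\sigma$ is at most $c(K)$. Proposition \ref{fill} then gives a Lipschitz extension to $\sigma$ whose energy is at most $c(K)$ times that on $\partial\sigma$. The faces of $\sigma$ are faces of every $Q\supset\sigma$, so \eqref{faces} persists.

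When dimension $n$ has been reached, we put $w^\pm=\tilde w\circ\phi^{-1}$ on $\phi(S_i)$, using the two possible choices of boundary values. Summing \eqref{faces} over the lattice cubes and using \eqref{goodgrid} gives the estimate.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

The argument has five steps. Throughout, $F$, $(u_j)$ and $u$ are as in the theorem, and constants may depend on $F$. Since $|z|\le J(z)$, the sequence is bounded in $W^{1,p}_\loc$ and converges to $u$ in $L^p_\loc$. Moreover $u\in\BV_\loc$, and $u\in W^{1,p}_\loc$ if $p>1$. The hypotheses and the excess are invariant under the rescaling $u_j\mapsto u_j(x_0+r\,\cdot)/r$.

\subsection{Bounds for shifted integrands}
For $A\in\M$ put $F_A(z)=F(A+z)-F(A)-F'(A)[z]$.

\begin{lemma}\label{shift}
Let $|A|\le m$ and $\bA=F''(A)$. With $c=c(m)$, the following hold for all $z\in\M$, all $|\xi|\le1$ and all compactly supported Lipschitz $\varphi$:
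\begin{gather}
|F_A(z)|\le cE(z),\label{s1}\\
\big|F_A(z+\xi)-F_A(z)-\bA[z,\xi]\big|\le c\big(E(z)|\xi|+|\xi|^2\big),\label{s2}\\
\int_{\R^n}E(\nabla\varphi)\dd x\le c\int_{\R^n}F_A(\nabla\varphi)\dd x .\label{s3}
\end{gather}
Furthermore $\bA[\zeta,\zeta]\ge|\zeta|^2/c$ for all $\zeta$ of rank one.
\end{lemma}

\begin{proof}
By (H2), $F$ is quasiconvex and hence convex in each entry of the matrix. Each partial derivative of $F$ thus lies between two difference quotients of unit step. So (H1) and Lemma \ref{alg}(b) give $|F'(z)|\le cJ(z)^p$. Using this for $|z|>1$, and Taylor's formula for $|z|\le1$, we obtain
\[
|F_A(z)|+|F_A'(z)-\bA z|\le cE(z).
\]
This contains \eqref{s1}. Integration along the segment from $z$ to $z+\xi$, together with Lemma \ref{alg}(b), gives \eqref{s2}.

For \eqref{s3}, consider $f(Y)=|Y|^p$ on the hyperplane of arrays whose first entry is $1$. On this hyperplane $f$ has a positive definite Hessian. Put
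\[
R_A(z)=f(M(A+z))-f(M(A))-f'(M(A))[M(A+z)-M(A)]
\]
and $t=|M(A+z)-M(A)|$. Then $e(t)\le cR_A(z)$. For bounded $t$ this comes from the Hessian. For large $t$ it comes from convexity along rays if $p=1$, and from the growth of $f$ if $p>1$.

Next, $t\ge|z|$ and $J(z)\le cJ(A+z)\le c(1+t)$. Hence $E(z)\le c\,e(t)\le cR_A(z)$, by Lemma \ref{alg}(a). Since the minors are null Lagrangians, (H2) yields
\[
\int F_A(\nabla\varphi)\dd x\ge\ell\int\big(J(A+\nabla\varphi)^p-J(A)^p\big)\dd x=\ell\int R_A(\nabla\varphi)\dd x ,
\]
and \eqref{s3} follows. Applying \eqref{s3} to $s\varphi$ and letting $s\to0$ gives $\int|\nabla\varphi|^2\le c\int\bA[\nabla\varphi,\nabla\varphi]$. This implies the last assertion.
\end{proof}

Let $a$ be affine with $\nabla a=A$, and put $v_j=u_j-a$. Then \eqref{locmin} says that
\begin{equation}\label{shiftmin}
\int_OF_A(\nabla v_j)\dd x\le\int_OF_A(\nabla v_j+\nabla\varphi)\dd x+\delta_j(O)
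\end{equation}
for all Lipschitz $\varphi$ with compact support in $O\Subset\Omega$.

\subsection{A Caccioppoli inequality}
For an affine map $a$ we write
\[
\Psi(x_0,r,a)=r^{-n}\int_{Q_r(x_0)}e\Big(\frac{|u-a|}r\Big)\dd x .
\]

\begin{proposition}\label{cacc}
Let $Q_r(x_0)\subset\Omega$, and let $a$ be affine with $A=\nabla a$ and $|A|\le m$. Let $R\ge8$ be an even integer and put $\rho=r/R$. Assume that every cube $Q\subset Q_r(x_0)$ of side $3\rho$ satisfies
\begin{equation}\label{cacchyp}
\limsup_{j\to\infty}\ \rho^{-n}\int_Q\Big(E(\nabla u_j-A)+e\Big(\frac{|u-a|}\rho\Big)\Big)\dd x\le K .
\end{equation}
Then, with $c=c(m,K)$ independent of $R$,
\begin{equation}\label{caccineq}
\Phi(x_0,\tfrac r2,A)\le\frac cR\,\Phi(x_0,r,A)+cR^{\bar p}\,\Psi(x_0,r,a).
\end{equation}
\end{proposition}

\begin{proof}
Rescale so that $x_0=0$, $\rho=1$ and $r=R$. Put $v_j=u_j-a$ and $\omega_j=E(\nabla v_j)+e(|v_j|)$. Since $u_j\to u$ in $L^p_\loc$, for large $j$ we have $\int_{\hat Q}\omega_j\dd x\le K+1$ for all lattice cubes $Q$ with $\hat Q\subset Q_R$.

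There are at least $R/4$ integers $i$ with $\frac R2+1\le i\le R-2$, and almost every point lies in at most three of the sets $\hat S_i$. So for some such $i=i(j)$,
\[
\int_{\hat S_i}\omega_j\dd x\le\frac{12}R\int_{Q_R}\omega_j\dd x .
\]
Apply Proposition \ref{cutoff} to $v_j$, and put $U=\phi(Q_i)$ and $S=\phi(S_i)$. Then $Q_{R/2}\subset U$, $S\subset\hat S_i$ and $U\cup S\subset\mathring Q_R$.

We first use \eqref{s3} for $w^-$, extended by zero. With \eqref{s1} it gives
\[
\frac1c\int_UE(\nabla v_j)\dd x\le\int_UF_A(\nabla v_j)\dd x+c\int_SE(\nabla w^-)\dd x .
\]
Next we use \eqref{shiftmin} with $\varphi=w^+-v_j$, extended by zero. As $w^+=0$ on $U$, we find
\[
\int_UF_A(\nabla v_j)\dd x\le c\int_S\big(E(\nabla w^+)+E(\nabla v_j)\big)\dd x+\delta_j(\mathring Q_R).
\]
Together these bounds yield
\[
\int_{Q_{R/2}}E(\nabla v_j)\dd x\le\frac{c(m,K)}R\int_{Q_R}\omega_j\dd x+c\,\delta_j(\mathring Q_R).
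\]
Let $j\to\infty$, divide by $R^n$, and use $e(t)\le cR^{\bar p}e(t/R)$.
\end{proof}

\subsection{Approximation by harmonic maps}
This is the step taken from \cite{GK1}. Fix $q=\frac{2n}{2n-1}$, so that $1<q<\frac n{n-1}\le2$.

\begin{proposition}\label{harm}
Let $Q_1\subset\Omega$, $|A|\le m$ and $\Phi:=\Phi(0,1,A)\le1$. Let $a$ be the affine map with $\nabla a=A$ and $\int_{Q_1}(u-a)\dd x=0$. Then there is a solution $h$ of $\di F''(A)\nabla h=0$ in $\mathring Q_1$ such that, with $c=c(m)$,
\[
\sup_{Q_{1/2}}\big(|h|+|\nabla h|+|\nabla^2h|\big)\le c\Phi^{1/2},\qquad\int_{Q_{1/2}}e(|u-a-h|)\dd x\le c\Phi^q .
\]
\end{proposition}

\begin{proof}
Write $\bA=F''(A)$, $v=u-a$ and $v_j=u_j-a$. Lemma \ref{alg}(a), the Poincar\'e inequality, Lemma \ref{poincare}(b) and Fatou's lemma give
\begin{equation}\label{vbounds}
\int_{Q_1}|v|\dd x\le c\Phi^{1/2},\qquad\int_{Q_1}e(|v|)^{\frac n{n-1}}\dd x\le c\Phi^{\frac n{n-1}} .
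\end{equation}
Let $\varphi\in C_c^\infty(\mathring Q_1,\R^N)$ with $|\nabla\varphi|\le1$, and let $0<s\le1$. Insert $s\varphi$ in \eqref{shiftmin}, use \eqref{s2} and let $j\to\infty$. This gives
\[
0\le s\int\bA[Dv,\nabla\varphi]+c(s\Phi+s^2),
\]
where $Dv$ is the distributional derivative. Divide by $s$ and let $s\to0$. After replacing $\varphi$ by its multiples we get
\[
\Big|\int\bA[Dv,\nabla\varphi]\Big|\le c\,\Phi\,\|\nabla\varphi\|_{L^\infty}\qquad\text{for all }\varphi\in C_c^\infty(\mathring Q_1,\R^N).
\]
By the theorems of Hahn--Banach and Riesz, $\di\bA Dv=\di\lambda$ in $\mathring Q_1$ for a measure $\lambda$ of total variation at most $c\Phi$.

Let $\psi$ be the potential from Lemma \ref{linear}(b), so that $\|\psi\|_{L^q(Q_1)}\le c\Phi$. Then $h=v-\psi$ solves the homogeneous system, and $\|h\|_{L^1(Q_1)}\le c\Phi^{1/2}$. Lemma \ref{linear}(a) gives the first estimate. In particular $|h|\le c_2$ on $Q_{1/2}$ for some $c_2=c_2(m)\ge1$.

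Where $|\psi|\le2c_2$ we have $e(|\psi|)\le c|\psi|^q$. At the other points of $Q_{1/2}$ we have $|v|\ge\frac12|\psi|\ge1$, and so $e(|\psi|)\le c\,e(|v|)^{n/(n-1)}$. The second estimate now follows from \eqref{vbounds}.
\end{proof}

\subsection{Excess decay estimate}

\begin{proposition}\label{decay}
For each $m\ge1$ there are $\theta,\varepsilon\in(0,1)$ and $c>0$ with the following property. If $Q_r(x_0)\subset\Omega$, $|A|\le m$ and $\Phi(x_0,r,A)\le\varepsilon$, then there is $A'\in\M$ such that
\[
|A'-A|^2\le c\,\Phi(x_0,r,A),\qquad\Phi(x_0,\theta r,A')\le\theta\,\Phi(x_0,r,A).
\]
\end{proposition}

\begin{proof}
Assume $x_0=0$ and $r=1$, and write $\Phi=\Phi(0,1,A)$. With $a$ and $h$ from Proposition \ref{harm}, put
\[
a'(x)=a(x)+h(0)+\nabla h(0)x,\qquad A'=\nabla a' .
\]
Then $|A'-A|^2\le c\Phi$, so $|A'|\le m+1$ if $\varepsilon$ is small. For $0<\rho\le\frac12$ we have $|h-h(0)-\nabla h(0)x|\le c\rho^2\Phi^{1/2}$ on $Q_\rho$. Hence Lemma \ref{alg}(b), Proposition \ref{harm} and \eqref{eprop} give
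\begin{equation}\label{two}
\Phi(0,\rho,A')\le c\rho^{-n}\Phi,\qquad\Psi(0,\rho,a')\le c\big(\rho^2\Phi+\rho^{-n-\bar p}\Phi^q\big).
\end{equation}

Take the constant $c(m+1,1)$ of Proposition \ref{cacc}, and fix $R=R(m)$ with $c(m+1,1)/R\le\frac18$. Let $\theta=2^{-k}$, where $k\ge2$ will be chosen below. Consider a cube $Q_\rho$ with $\theta\le\rho\le\frac12$ and the affine map $a'$. By \eqref{two}, the left side of \eqref{cacchyp} is at most $c\theta^{-n-\bar p}\Phi$. This is at most $1$ if $\varepsilon$ is small in terms of $m$ and $\theta$. So the numbers $\Phi_i=\Phi(0,2^{-i},A')$ satisfy $\Phi_1\le c\Phi$ and
\[
\Phi_{i+1}\le\tfrac18\Phi_i+c\big(4^{-i}\Phi+\theta^{-n-\bar p}\Phi^q\big),\qquad1\le i<k .
\]
Summing the geometric series we obtain
\[
\Phi(0,\theta,A')\le c_3\big(\theta^2+\theta^{-n-\bar p}\Phi^{q-1}\big)\Phi,
\]
with $c_3=c_3(m)$ independent of $k$. Choose $k$ so that $c_3\theta\le\frac12$. Then decrease $\varepsilon$ so that $c_3\theta^{-n-\bar p}\varepsilon^{q-1}\le\frac12\theta$.
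\end{proof}

\subsection{Iteration and conclusion}
The excess records oscillation and concentration of the whole sequence, so Lebesgue's theorem alone does not make it small. For this we use Proposition \ref{cacc} with a large $K$.

\begin{proposition}\label{ae}
Suppose that $J(\nabla u_j)^p\Leb$ converges weakly$^*$ to a Radon measure $\nu$ on $\Omega$. Then for almost every $x_0\in\Omega$ there is $A\in\M$ such that $\Phi(x_0,r,A)\to0$ as $r\to0$.
\end{proposition}

\begin{proof}
Almost every $x_0$ has the following two properties. First, $r^{-n}|\nu-b\Leb|(Q_r(x_0))\to0$ for some finite $b\ge0$. Second, $u$ is differentiable at $x_0$ in the $L^p$ sense \cite[Chapter 6]{EG}. As $e(t)\le c(t+t^p)$, the latter gives an affine map $a$ with $\Psi(x_0,r,a)\to0$. Put $A=\nabla a$.

By Lemma \ref{alg}(b) there is a constant $c_A$ such that
\[
\limsup_{j\to\infty}\int_QE(\nabla u_j-A)\dd x\le c_A\,\nu(Q)\qquad\text{for every cube }Q\subset\Omega .
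\]
Fix an even integer $R\ge8$. If $Q\subset Q_r(x_0)$ has side $3\rho=3r/R$, then $\rho^{-n}\nu(Q)\le3^nb+o(1)$ as $r\to0$, uniformly in $Q$. So for small $r$ condition \eqref{cacchyp} holds with $K=3^nc_Ab+1$, and this $K$ does not depend on $R$. Now \eqref{caccineq} gives
\[
\limsup_{r\to0}\Phi(x_0,\tfrac r2,A)\le\frac{c(|A|+1,K)}{R}\,2^nc_Ab .
\]
It remains to let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\theta$ and $\varepsilon$ from Proposition \ref{decay} for the bound $m+1$. Assume \eqref{small} and write $\Phi=\Phi(x_0,r,A)$. For $x\in Q_{r/2}(x_0)$ we have $\Phi(x,\frac r2,A)\le2^n\Phi$. Starting from $A_0=A$, repeated use of Proposition \ref{decay} gives matrices $A_k$ with
\[
\Phi(x,\theta^k\tfrac r2,A_k)\le2^n\theta^k\Phi,\qquad|A_{k+1}-A_k|\le c\,\theta^{k/2}\Phi^{1/2}.
\]
The induction is legitimate if $2^n\varepsilon_m\le\varepsilon$ and $c\,\varepsilon_m^{1/2}\sum_k\theta^{k/2}\le1$, since then $|A_k|\le m+1$ for all $k$. The limit $A(x)=\lim_kA_k$ satisfies $|A(x)-A|\le c\Phi^{1/2}$, and by Lemma \ref{alg}(b),
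\begin{equation}\label{morrey}
\Phi(x,\rho,A(x))\le c\,\frac\rho r\,\Phi\qquad\text{for }0<\rho\le\tfrac r2 .
\end{equation}
Lemma \ref{alg}(a) and lower semicontinuity of the total variation now yield
\[
|Du-A(x)\Leb|\big(\mathring Q_\rho(x)\big)\le c\rho^n\Big(\frac\rho r\Phi\Big)^{1/2}.
\]
Thus $Du$ is absolutely continuous on $V=\mathring Q_{r/2}(x_0)$, with density $A(\cdot)$. Comparing overlapping cubes shows that $A(\cdot)$ satisfies \eqref{holder}. So $u\in C^{1,1/2}(V)$ and $\nabla u=A(\cdot)$.

Cover a compact set $C\subset V$ by at most $c(r/\rho)^n$ cubes $Q_\rho(x)\subset V$. On each of them use \eqref{morrey}, \eqref{holder} and Lemma \ref{alg}(b). This gives
\[
\limsup_{j\to\infty}\int_CE(\nabla u_j-\nabla u)\dd x\le c\,r^{n-1}\rho
\]
for all small $\rho$. Hence $E(\nabla u_j-\nabla u)\to0$ in $L^1_\loc(V)$.

By \eqref{s1} we have $|F(y+z)-F(y)|\le c(E(z)+|z|)$ for $y$ in a bounded set. Therefore $F(\nabla u_j+\nabla\varphi)\to F(\nabla u+\nabla\varphi)$ in $L^1_\loc(V)$ for every Lipschitz $\varphi$. It follows from \eqref{locmin} that $u$ is minimizing under Lipschitz perturbations with compact support in $V$. In particular $\di F'(\nabla u)=0$ in $V$. The difference quotients of $u$ solve linear systems with $C^{0,1/2}$ coefficients, and these are Legendre--Hadamard elliptic by Lemma \ref{shift}. Schauder theory \cite[Chapter 10]{Giusti} and induction give $u\in C^\infty(V)$.

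Finally, pass to a subsequence for which $J(\nabla u_j)^p\Leb$ converges weakly$^*$. It is again locally minimizing. Let $\Omega_u$ be the union of the open cubes $\mathring Q_{r/2}(x_0)$ for which this subsequence satisfies \eqref{small} with some $m$ and $A$. By Proposition \ref{ae}, $\Omega_u$ has full measure, and the remaining assertions have just been proved on each of its cubes.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dirichlet}]
Every $v\in\Lip_g$ has compact support, and $\nabla v=\nabla g$ a.e. off $\Omega$. So \eqref{s3} with $A=0$ gives
\[
\int_\Omega E(\nabla v)\dd x\le c\int_\Omega F(\nabla v)\dd x+c(g,\Omega).
\]
Hence the infimum in \eqref{problem} is finite, and minimizing sequences have $\int_\Omega J(\nabla u_j)^p\dd x$ bounded. They therefore subconverge in $L^1$ to maps in $\BV$, which minimize $\mathscr F_g$. Conversely, a diagonal argument shows that every minimizer of $\mathscr F_g$ is the limit of a minimizing sequence.

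A minimizing sequence is locally minimizing because $u_j+\varphi\in\Lip_g$, so Theorem \ref{main} applies. For $F=J$ the equation $\di F'(\nabla u)=0$ is the minimal surface system. Its smooth solutions are real analytic \cite[Section 6.7]{Morrey}.
\end{proof}

\section{Extensions}\label{sec:ext}

The relaxed area is usually studied without boundary values, as in \cite{AD}. For $u\in L^1(\Omega,\R^N)$, let $\mathscr F[u]$ be defined as in \eqref{relax}, but with arbitrary locally Lipschitz maps $u_j$ on $\Omega$. We call $u$ a \emph{local minimizer} if $\mathscr F[u]<\infty$ and $\mathscr F[u]\le\mathscr F[u+\varphi]$ for every $\varphi\in L^1$ with compact support in $\Omega$.

\begin{corollary}
Assume \eqref{range} and \emph{(H0)--(H2)}, and suppose that $F\ge\ell'J^p$ for some $\ell'>0$. Then every local minimizer of $\mathscr F$ is smooth on an open set of full measure. This applies to the relaxed area in every dimension and codimension.
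\end{corollary}

\begin{proof}
Choose $u_j\to u$ in $L^1$ with $\int_\Omega F(\nabla u_j)\dd x\to\mathscr F[u]$. The lower bound for $F$ shows that $\int_\Omega J(\nabla u_j)^p\dd x$ is bounded for large $j$. Suppose that \eqref{locmin} fails for some $O\Subset\Omega$. Then, along a subsequence, there are $\delta>0$ and Lipschitz maps $\varphi_j$ supported in $O$ with
\[
\int_\Omega F(\nabla u_j+\nabla\varphi_j)\dd x\le\int_\Omega F(\nabla u_j)\dd x-\delta .
\]
The $\varphi_j$ are bounded in $W^{1,1}$, so they subconverge in $L^1$ to a map $\varphi$ supported in $\overline O$. Then $\mathscr F[u+\varphi]\le\mathscr F[u]-\delta$, which is a contradiction. So $(u_j)$ is locally minimizing and Theorem \ref{main} applies.
\end{proof}

Condition \eqref{range} entered only through Proposition \ref{fill}. If that proposition holds for $k\ge3$ and $\frac{k+1}k\le p\le k$, then Theorem \ref{main} holds for all $n$ and $p$ with the same proof. We do not know whether it does.

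\end{document}
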